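# Smooth macro-elements of the lowest degree, and their commuting exact sequences, in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct $C^r$ macro-elements of polynomial degree $r+1$, the lowest possible, for every $r$ and every space dimension $n$, on arbitrary meshes of simplices or convex polytopes. Their only degrees of freedom are the derivatives of order at most $r$ at the vertices, and they contain all polynomials of degree $r+1$. The best previous construction for general $n$ and $r$ has degree $2^{n-1}\lfloor 3r/2\rfloor+1$. On simplicial meshes, one split of the reference simplex serves all elements, and the approximation order is optimal. We also obtain commuting exact sequences for the de Rham complex in which every space has maximal smoothness.

## 1. Introduction

We construct finite elements of class $C^r$ whose shape functions are piecewise polynomials of degree $r+1$. The construction works for every $r\ge0$, in every dimension $n$, and with no geometric condition on the mesh. The degree cannot be lowered, since a $C^r$ piecewise polynomial of degree $r$ on a connected domain is a single polynomial.

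By a $C^r$ *macro-element* we mean a space of piecewise polynomials on a subdivision of each element, together with unisolvent degrees of freedom whose matching between elements produces a $C^r$ function. Elements are subdivided in order to lower the degree. How far it can be lowered is a classical question; see [17].

In the plane, the answer is $r+1$. This is due to Powell and Sabin [21] for $r=1$ and to Wang and Shi [25] in general; see also [19].

Much less is known for $n\ge3$. After the $C^1$ cubics of Worsey and Farin [26], $C^1$ quadratics were obtained in [27, 24] under geometric constraints on the mesh. For $n=3$, Schumaker, Sorokina and Worsey [22] removed the constraints in 2009, and their element was reduced to vertex data in [2]. The trivariate elements of higher smoothness [1, 16, 20] have degrees far above $r+1$. For general $n$ and $r$, the first element, without subdivision, is due to Hu, Lin and Wu [15]. In 2026, Lin, Speleers and Wu [18] lowered its degree by using the Alfeld split, but the degree remains exponential in $n$. Table 1 collects these results. To our knowledge, for $n\ge3$ and $r\ge1$, the degree $r+1$ had been reached on arbitrary meshes only for $(n,r)=(3,1)$.

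**Table 1.** Smooth elements on simplicial meshes.

| construction | dimension | smoothness | degree | mesh |
|---|---|---|---|---|
| [21, 25, 19] | $2$ | $C^r$ | $r+1$ | arbitrary |
| [27, 24] | $n\ge 3$ | $C^1$ | $2$ | constrained |
| [22, 2] | $3$ | $C^1$ | $2$ | arbitrary |
| [1] | $3$ | $C^2$ | $9$ | arbitrary |
| [15] | $n$ | $C^r$ | $2^nr+1$ | arbitrary |
| [18] | $n\ge2$ | $C^r$ | $2^{n-1}\lfloor 3r/2\rfloor+1$ | arbitrary |
| Theorem 3.3 | $n$ | $C^r$ | $r+1$ | arbitrary |

The situation is similar for the de Rham complex. Spline sequences of maximal smoothness are standard on tensor-product meshes [4]. On simplicial meshes, there are macro-element sequences of low smoothness [7, 13, 14] and three-dimensional sequences of arbitrary smoothness and high degree [5]. For every $r\ge n-1$, we obtain a sequence
$$
A^0\xrightarrow{\ d\ }A^1\xrightarrow{\ d\ }\cdots\xrightarrow{\ d\ }A^n
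$$
with a commuting diagram, in which the $j$-forms are of class $C^{r-j}$ and of degree $r+1-j$. On a tetrahedron, its smallest instance consists of $C^2$ cubics, $C^1$ quadratics, continuous piecewise linear fields, and constants.

Let us outline the construction. Its plan is that of Cockburn and Fu [9], who build exact sequences with the usual $H^1$, $H(\mathrm{curl})$ and $H(\mathrm{div})$ conformity. They proceed by increasing dimension. On each cell, they start from a polynomial sequence and add the smallest filling spaces, and their derivatives, needed to realize the traces already chosen on the boundary. We do the same, taking as the trace of a function all its derivatives up to order $r$, tangential or not. Our spaces therefore have the form
$$
A^j(F)=P^j(F)\oplus\delta A^j(F)\oplus d\,\delta A^{j-1}(F).
$$

The difficulty is that the filling functions must be of class $C^r$ and of no higher degree than their traces. Multiplication by cut-off functions raises the degree, so we integrate instead. For an interior point $a$ of the cell, the operator
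$$
u\mapsto ku-(x-a)\cdot\nabla u
$$
lowers both the degree $k$ and the smoothness by one. We apply it to the boundary data, extend the result by induction, and invert the operator along the rays through $a$. If $a$ avoids finitely many hyperplanes, the inversion gains one derivative in *every* direction. Thus $r+1$ interior points per cell suffice.

Several ingredients have earlier sources. Integration along rays generates multivariate truncated powers [11]. Clouds of knots produce the maximally smooth splines of [12], which are not defined element by element. With one fixed center and polynomial input, our integral operator is essentially the lifting of [18]; here the center moves at every step. Systems of jets were proposed by Christiansen and Hu [7], who treated the orders zero and one. Our degrees of freedom are of the harmonic type of [8], and our notion of minimality follows [6].

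Section 2 states the general results, and Section 3 applies them to polytopal and simplicial meshes. The respective proofs are in Sections 4 and 5. Section 6 discusses what remains open.

## 2. A systematic construction of smooth macro-elements

We first fix the notation. We then state an extension theorem for piecewise polynomials, and two results that turn it into finite elements and exact sequences.

### 2.1. Notation

**Geometry.** A *mesh* is a finite set of compact convex polytopes in $\mathbb R^n$, called *cells*. It contains the faces of its cells, two cells are disjoint or meet in a common face, and every cell is a face of an $n$-dimensional one, called an *element*. The union of the cells is $\overline\Omega$, and its interior is $\Omega$.

We write $K$ for an element, $F$ and $G$ for cells, and $X$ for a union of cells. Every cell $F$ is oriented and has diameter $h_F$. Its interior, boundary and measure are taken in its affine hull. A *facet* is a face of codimension one.

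**Jets and traces.** A *jet of order* $\rho\ge0$ on $X$ is a family $J=(J_\alpha)_{\alpha\in\mathbb N^n,\,|\alpha|\le\rho}$ of continuous functions on $X$ such that
$$
J_\alpha(y)-J_\alpha(x)=\sum_{i}(y_i-x_i)\int_0^1J_{\alpha+e_i}(x+t(y-x))\,dt,\qquad|\alpha|<\rho, \tag{2.1}
$$
whenever $x$ and $y$ lie in one cell of $X$. On an element, or on $\overline\Omega$, a jet is the same as a $C^\rho$ function $u$, with $J_\alpha=\partial^\alpha u$. The *trace* of a jet on a smaller union of cells is the restriction of all the $J_\alpha$.

Jets with values in the space $\Lambda^j$ of alternating $j$-forms on $\mathbb R^n$ are defined componentwise. For $\dim F\ge1$, we use the inner product
$$
(J,J')_F:=\sum_\alpha \frac{h_F^{2(|\alpha|+j)}}{|F|}\int_FJ_\alpha\cdot J'_\alpha , \tag{2.2}
$$
with $j=0$ for scalar jets.

**Piecewise polynomials.** A *split* of an $m$-dimensional cell $F$ is a finite set $\Sigma(F)$ of $m$-simplices contained in $F$. A triangulation is an example, but we allow the simplices to overlap. With $\mathcal P_k$ the polynomials of degree at most $k$, we set
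$$
\mathcal P_k(\Sigma(F)):=\operatorname{span}\{p\,1_\sigma:\ p\in\mathcal P_k,\ \sigma\in\Sigma(F)\},
$$
and identify functions that agree almost everywhere on $F$. Given a split of every cell, $S^\rho_k(X)$ denotes the space of jets of order $\rho$ on $X$ such that
$$
J_\alpha|_F\in\mathcal P_{k-|\alpha|}(\Sigma(F))\qquad\text{for all cells }F\subset X\text{ and all }|\alpha|\le\rho .
$$

### 2.2. Admissible splits

Let $F$ have dimension $m\ge1$, and let $\Sigma(\partial F)$ be the union of the splits of its facets. For interior points $a_0,\dots,a_i$ of $F$, we denote by
$$
\Sigma(\partial F)*\{a_0,\dots,a_i\}
$$
the set of all $m$-simplices whose vertices are chosen among these points and the vertices of a single $\tau\in\Sigma(\partial F)$.

The points $a_0,\dots,a_r$ are *generic* if, for $1\le i\le r$, the point $a_i$ lies in the affine hull of no facet of a simplex of $\Sigma(\partial F)*\{a_0,\dots,a_{i-1}\}$. Such points exist, since each must avoid only finitely many hyperplanes.

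**Definition 2.1 (admissible splits).** A family of splits of the cells is *$r$-admissible* if $\Sigma(v)=\{v\}$ for every vertex $v$ and, for every cell $F$ of dimension $m\ge1$:

- (i) if $\sigma\in\Sigma(F)$, $G$ is a facet of $F$, and $\dim(\sigma\cap G)=m-1$, then $\sigma\cap G\in\Sigma(G)$;
- (ii) there are generic points $a_0,\dots,a_r$ such that $1_\sigma\in\mathcal P_0(\Sigma(F))$ for all $\sigma\in\Sigma(\partial F)*\{a_0,\dots,a_r\}$.

The rest of the paper depends on the following result.

**Theorem 2.2 (extension without increase of degree).** *Let the splits be $r$-admissible, and let $0\le\rho\le r$ and $k\ge\rho+1$.*

- (a) *For every cell $F$, the space $S^\rho_k(F)$ contains the jets of $\mathcal P_k$. For every element $K$, we have $S_k^\rho(K)=C^\rho(K)\cap\mathcal P_k(\Sigma(K))$.*
- (b) *For every cell $F$ of positive dimension, the trace $S^\rho_k(F)\to S^\rho_k(\partial F)$ is onto.*

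### 2.3. The construction of macro-elements

**Definition 2.3 (system).** Let a finite-dimensional space $B(F)$ of jets of order $\rho$ be given on every cell. Let $B(X)$ be the space of jets on $X$ whose trace on each cell $F\subset X$ lies in $B(F)$. We call $B$ a *system of order $\rho$ and degree $k$* if:

- (i) $B(F)$ contains the space $P(F)$ of jets on $F$ of polynomials of degree at most $k$;
- (ii) for $\dim F\ge1$, the traces of $B(F)$ on $\partial F$ are exactly $B(\partial F)$.

By Theorem 2.2, $S_k^\rho$ is a system. The next result reduces any system to a smallest one. We write $\mathring P(F)$ for the jets in $P(F)$ with zero trace on $\partial F$.

**Theorem 2.4.** *Let $r\ge0$ and $k\ge r+1$, and let $B$ be a scalar system of order $r$ and degree $k$. There is a system $A$ of the same order and degree, with*
$$
A(F)=P(F)\oplus\delta A(F)\subset B(F),
$$
*such that, for every $X$, the following degrees of freedom are unisolvent on $A(X)$:*

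- *the jet $J|_v$, for each vertex $v$ of $X$;*
- *the moments $(J,p)_F$, $p\in\mathring P(F)$, for each cell $F\subset X$ of positive dimension.*

The number of degrees of freedom does not depend on $B$, and the theorem applies to every system. Hence no system of order $r$ and degree $k$, piecewise polynomial or not, has smaller spaces than $A$.

### 2.4. The construction of commuting exact sequences

Let $n-1\le r\le k-1$. We consider $j$-forms of order $r-j$ and degree $k-j$, and denote their polynomial jets by $P^j(F)$. The exterior derivative acts on jets of positive order by
$$
(dJ)_\alpha:=\sum_i dx_i\wedge J_{\alpha+e_i}.
$$

If $r=n-1$, the $n$-forms have order $-1$, and we use the following conventions. A jet of order $-1$ is a single bounded function $J_0$ modulo sets of $n$-dimensional measure zero. It thus vanishes on cells of lower dimension, and we put $S_l^{-1}(K):=\mathcal P_l(\Sigma(K))$. The $(n-1)$-forms are then required to be Lipschitz on each element, where $d$ has its usual meaning.

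In all cases, $d$ commutes with traces and $d\circ d=0$. For $\dim F=j$, we write $\int_FJ$ for the integral of the $j$-form $J_0$ over $F$. Stokes' formula holds by (2.1), or by the Lipschitz property. For $\dim F\ge1$, we set
$$
Z^j(F):=\Big\{p\in\mathring P^j(F):\ dp=0,\ \text{ and }\int_Fp=0\text{ if }\dim F=j\Big\},\qquad Z^{n+1}(F):=\{0\}.
$$

**Theorem 2.5.** *For $0\le j\le n$, let $B^j$ be a system of $j$-forms of order $r-j$ and degree $k-j$, with $dB^j(F)\subset B^{j+1}(F)$. There are systems $A^j$ of the same orders and degrees, with*
$$
A^j(F)=P^j(F)\oplus\delta A^j(F)\oplus d\,\delta A^{j-1}(F)\subset B^j(F),
$$
*which have the following properties for every $X$.*

- (a) *The following degrees of freedom are unisolvent on $A^j(X)$: the jets at the vertices and, on each cell $F\subset X$ of positive dimension,*
$$
(J,z)_F,\ z\in Z^j(F);\qquad (dJ,z)_F,\ z\in Z^{j+1}(F);\qquad \int_FJ\ \text{ if }\dim F=j .
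$$
- (b) *The corresponding interpolators satisfy $d\,\Pi^j\omega=\Pi^{j+1}d\omega$ for all smooth forms $\omega$.*
- (c) *Integration over cells induces an isomorphism from the cohomology of $A^\bullet(X)$ onto $H^\bullet(X;\mathbb R)$. In particular, on every cell the sequence*
$$
0\to\mathbb R\to A^0(F)\to A^1(F)\to\cdots\to A^n(F)\to0
$$
*is exact.*

As before, these spaces have the smallest dimensions among all systems satisfying the hypotheses. By Theorem 2.2, we may take $B^j=S^{r-j}_{k-j}\otimes\Lambda^j$.

## 3. Applications

We now exhibit two families of admissible splits and describe the resulting elements.

### 3.1. Polytopal meshes

The first family is explicit and needs no triangulation.

**Theorem 3.1.** *On any mesh, put $\Sigma(v)=\{v\}$ for the vertices. Then, by increasing dimension, choose generic points in each cell $F$ and put*
$$
\Sigma(F):=\Sigma(\partial F)*\{a_0,\dots,a_r\}.
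$$
*These splits are $r$-admissible. If $K$ is a simplex, $\Sigma(K)$ has at most $(n+1)!\binom{n(r+1)+1}{n+1}$ members.*

### 3.2. Simplicial meshes

The second family consists of triangulations, given by a fixed rule in barycentric coordinates. For it, the *whole* spline space has a local basis and a dimension independent of the geometry.

**Theorem 3.2.** *For each $r\ge0$, there are triangulations $\Delta^m$ of the reference $m$-simplex, $m\ge0$, with the following properties.*

- (a) *$\Delta^m$ is invariant under permutations of the vertices and restricts to $\Delta^{m-1}$ on each facet.*
- (b) *On every simplicial mesh, the affine images of the $\Delta^m$ form a conforming refinement and an $r$-admissible family of splits.*
- (c) *For $0\le\rho\le r$ and $k\ge\rho+1$, the space of all $C^\rho$ splines of degree $k$ on this refinement has dimension $\sum_{m=0}^nc_mN_m$. Here $N_m$ is the number of $m$-cells of the original mesh, and $c_m$ depends only on $m,n,r,\rho,k$. The space has a basis in which each function is supported in the elements containing a single cell.*

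### 3.3. The elements of lowest degree

Taking $k=r+1$, we answer the question of the Introduction.

**Theorem 3.3.** *Let $n\ge1$ and $r\ge0$. On any mesh with $r$-admissible splits, there are spaces*
$$
\mathcal P_{r+1}\subset A(K)\subset C^r(K)\cap\mathcal P_{r+1}(\Sigma(K))
$$
*on which the values $\partial^\alpha u(v)$, for $|\alpha|\le r$ and $v$ a vertex of $K$, are unisolvent. If these values are prescribed at the vertices of the mesh, the local interpolants form a function in $C^r(\overline\Omega)$.*

For example, every tetrahedral mesh carries a $C^2$ cubic element with $40$ degrees of freedom. Every simplicial mesh in $\mathbb R^n$ carries a $C^1$ quadratic element with $(n+1)^2$ degrees of freedom.

**Theorem 3.4.** *Let $r\ge n-1$. On any mesh with $r$-admissible splits, there is a sequence with properties (b) and (c) of Theorem 2.5 such that*
$$
\mathcal P_{r+1-j}\otimes\Lambda^j\subset A^j(K),\qquad A^j(\overline\Omega)\subset S^{r-j}_{r+1-j}(\overline\Omega)\otimes\Lambda^j .
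$$
*Its degrees of freedom are the derivatives of order at most $r-j$ at the vertices and, for $j\ge1$, the integrals over the $j$-cells.*

**Table 2.** Dimensions of the spaces of Theorem 3.4 on a simplex.

| $n$ | $r$ | $A^0$ | $A^1$ | $A^2$ | $A^3$ | $A^4$ |
|---|---|---|---|---|---|---|
| 3 | 2 | 40 | 54 | 16 | 1 | |
| 3 | 3 | 80 | 126 | 52 | 5 | |
| 4 | 3 | 175 | 310 | 160 | 25 | 1 |

### 3.4. Approximation and stability

Let $\Omega$ be a Lipschitz domain with a simplicial mesh, in which the ratio of the diameter to the inradius of each element is at most $\theta$. We use the splits of Theorem 3.2 and any $k\ge r+1$.

Let $A^j$ be the spaces constructed in Section 4.3 from $S^{r-j}_{k-j}\otimes\Lambda^j$. In part (a) below, we also allow the scalar space constructed in Section 4.2 from $S^r_k$, with $j=0$ and any $r\ge0$. We write $\Omega_K$ for the union of the elements that meet $K$.

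**Theorem 3.5.**

- (a) *There is a linear operator $I_h$ into $A^j(\overline\Omega)$ such that, for $1\le p\le\infty$ and integers $0\le s\le k+1-j$ and $0\le l\le\min\{s,r+1-j\}$,*
$$
|\omega-I_h\omega|_{W^{l,p}(K)}\le C\,h_K^{s-l}\,|\omega|_{W^{s,p}(\Omega_K)},\qquad C=C(n,r,k,\theta).
$$
- (b) *Suppose that the mesh is also quasi-uniform, and let $0\le j<n$. Every $\omega\in dA^j(\overline\Omega)$ has a potential $\eta\in A^j(\overline\Omega)$ with*
$$
d\eta=\omega,\qquad\|\eta\|_{H^1(\Omega)}\le C\|\omega\|_{L^2(\Omega)} .
$$
*Here $C$ depends also on $\Omega$ and on the quasi-uniformity constant.*

Thus the element of Theorem 3.3 approximates with the optimal order $r+2$ in $L^p$.

## 4. Proofs of the results in Section 2

### 4.1. Proof of Theorem 2.2

**Lemma 4.1.** *For every cell $F$, we have $1_F\in\mathcal P_0(\Sigma(F))$. If $w\in\mathcal P_l(\Sigma(F))$ is continuous on $F$, then $w|_G\in\mathcal P_l(\Sigma(G))$ for every face $G$ of $F$.*

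*Proof.* The first claim follows by induction on the dimension. If $1_G=\sum c_\tau1_\tau$ on a facet $G$, then $1_{\operatorname{conv}(a_0,G)}=\sum c_\tau1_{\operatorname{conv}(a_0,\tau)}$ almost everywhere. We sum over the facets and use Definition 2.1(ii).

For the second claim, it suffices to consider a facet $G$. Write $w=\sum p_\sigma1_\sigma$. Each $\sigma\cap G$ is empty or a face of $\sigma$. So, for almost every $y\in G$, each $\sigma$ either misses $y$ or has $\sigma\cap G$ as a facet with $y$ in its interior. In the latter case, $\sigma$ contains a neighborhood of $y$ in $F$. By continuity,
$$
w(y)=\sum_{\dim(\sigma\cap G)=\dim G}p_\sigma(y)\,1_{\sigma\cap G}(y),
$$
and Definition 2.1(i) applies. ∎

Part (a) follows, since $\partial^\alpha u=\sum(\partial^\alpha p_\sigma)1_\sigma$ almost everywhere if $u=\sum p_\sigma1_\sigma$. The lemma also shows that the piecewise polynomial condition defining $S_k^\rho(X)$ need only be checked on the maximal cells of $X$. We prove part (b) in five steps.

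**Step 1: reduction to a cell of full dimension.** Let $m=\dim F$. Jets transform by the chain rule under affine changes of coordinates, and the spaces $S^\rho_k$ are preserved. So we may assume that $F\subset\mathbb R^m\times\{0\}$.

Write the multi-indices as $(\alpha,\beta)\in\mathbb N^m\times\mathbb N^{n-m}$. Condition (2.1) does not couple different $\beta$. For fixed $\beta$, the functions $J_{(\alpha,\beta)}$ form a jet in $m$ variables, of order $\rho-|\beta|$ and degree $k-|\beta|$. These jets can be extended separately. Hence we may work in $\mathbb R^m$.

Let $a_0,\dots,a_r$ be the points of Definition 2.1(ii). Put $\Sigma_\rho:=\Sigma(\partial F)*\{a_0,\dots,a_\rho\}$ and $\Sigma_{-1}:=\emptyset$. Since $\mathcal P_k(\Sigma_\rho)\subset\mathcal P_k(\Sigma(F))$, it is enough to prove the following claim, by induction on $\rho\le r$:

> For every $k\ge\rho+1$, every $J\in S^\rho_k(\partial F)$ is the trace of a function in $C^\rho(F)\cap\mathcal P_k(\Sigma_\rho)$.

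**Step 2: two operators.** Take $a_\rho$ as the origin. Let $\gamma$ be the positively homogeneous function of degree one that equals $1$ on $\partial F$. For $l\ge1$, a function $g$ on $\partial F$, and a function $w$ on $F$ extended by zero, define
$$
H_lg(x):=\gamma(x)^l\,g\big(x/\gamma(x)\big),\qquad T_lw(x):=\int_1^\infty t^{-l-1}w(tx)\,dt,\qquad x\in F,
$$
with $H_lg(0):=0$.

**Lemma 4.2.** *Let $g$ be continuous on $\partial F$, with $g|_G\in\mathcal P_l(\Sigma(G))$ on each facet $G$. Let $w\in\mathcal P_{l-1}(\Sigma_{\rho-1})$. Then $H_lg$ and $T_lw$ are continuous on $F$ and belong to $\mathcal P_l(\Sigma_\rho)$. On $\partial F$, we have $H_lg=g$ and $T_lw=0$.*

*Proof.* The boundary values and the continuity of $H_lg$ are immediate. For an $(m-1)$-simplex $\tau$ whose affine hull misses the origin, let $\ell_\tau$ be the linear function that equals $1$ on $\tau$. For $\tau\in\Sigma(\partial F)$ and $p\in\mathcal P_l$, we have
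$$
H_l(p1_\tau)(x)=\ell_\tau(x)^l\,p\big(x/\ell_\tau(x)\big)\,1_{\operatorname{conv}(0,\tau)}(x).
$$
This function belongs to $\mathcal P_l(\Sigma_\rho)$.

Now let $W$ be the union of the hyperplanes spanned by the facets of the simplices of $\Sigma_{\rho-1}$. Outside $W$, the function $w=\sum p_\sigma1_\sigma$ is continuous and does not depend on the representation. By genericity, $0\notin W$. Hence, for *every* $x$, we have $tx\in W$ for only finitely many $t$. So $T_lw$ is well defined at every point, and it is continuous by dominated convergence.

To identify $T_lw$, we may assume that $w=p1_\sigma$, with $p$ homogeneous of degree $i\le l-1$. The set $\{t\ge1:tx\in\sigma\}$ is an interval, possibly empty. It begins at $t=1$ if $x\in\sigma$. Its other endpoints are the values $t=1/\ell_\tau(x)$ at which the ray crosses a facet $\tau$ of $\sigma$. Such a crossing occurs with $t\ge1$ exactly when $x\in\operatorname{conv}(0,\tau)\setminus\{0\}$. Integrating $t^{i-l-1}p(x)$, we get, almost everywhere,
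$$
T_l(p1_\sigma)=\frac{p}{l-i}\Big(1_\sigma+\sum_{\tau}\varepsilon_\tau\,\ell_\tau^{\,l-i}\,1_{\operatorname{conv}(0,\tau)}\Big).
$$
Here $\tau$ runs over the facets of $\sigma$, with $\varepsilon_\tau=1$ if $\sigma\subset\{\ell_\tau\ge1\}$ and $\varepsilon_\tau=-1$ otherwise. All the simplices on the right belong to $\Sigma_\rho$, and all the polynomials have degree at most $l$. ∎

For $\rho=0$, the function $H_kJ_0$ proves the claim. From now on, let $\rho\ge1$.

**Step 3: lowering the order.** For $y\in\partial F$ and $|\alpha|\le\rho-1$, set
$$
J'_\alpha(y):=(k-|\alpha|)J_\alpha(y)-\sum_iy_iJ_{\alpha+e_i}(y).
$$
We show that $J'\in S^{\rho-1}_{k-1}(\partial F)$. Its components are continuous. If the vector $b$ is tangent to a facet $G$ and $|\alpha|\le\rho-2$, then (2.1) gives
$$
\partial_bJ'_\alpha=(k-|\alpha|-1)\sum_sb_sJ_{\alpha+e_s}-\sum_{i,s}y_ib_sJ_{\alpha+e_i+e_s}=\sum_sb_sJ'_{\alpha+e_s}.
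$$
So $J'$ is a jet.

To check its degree, fix $y^0\in G$ and write $J_\alpha|_G=\sum p_\tau1_\tau$, with $p_\tau\in\mathcal P_{k-|\alpha|}$. Since $y-y^0$ is tangent to $G$, we have, almost everywhere on $G$,
$$
J'_\alpha=\sum_\tau\big[(k-|\alpha|)p_\tau-(y-y^0)\cdot\nabla p_\tau\big]1_\tau-\sum_iy_i^0J_{\alpha+e_i}.
$$
By Euler's identity, the terms of degree $k-|\alpha|$ in the bracket cancel. Hence $J'_\alpha|_G\in\mathcal P_{k-1-|\alpha|}(\Sigma(G))$.

By the induction hypothesis, $J'$ is the trace of a function $u'\in C^{\rho-1}(F)\cap\mathcal P_{k-1}(\Sigma_{\rho-1})$.

**Step 4: the extension.** For $|\alpha|\le\rho$, define
$$
u_\alpha:=H_{k-|\alpha|}J_\alpha+T_{k-|\alpha|}\,\partial^\alpha u' ,
$$
where the derivatives of order $\rho$ are taken piecewise. We have $k-|\alpha|\ge1$ and $\partial^\alpha u'\in\mathcal P_{k-|\alpha|-1}(\Sigma_{\rho-1})$. By Lemma 4.2, each $u_\alpha$ is continuous on $F$, belongs to $\mathcal P_{k-|\alpha|}(\Sigma_\rho)$, and equals $J_\alpha$ on $\partial F$. This includes the case $|\alpha|=\rho$, in which $\partial^\alpha u'$ may be discontinuous.

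**Step 5: the $u_\alpha$ are the derivatives of $u_0$.** Let $|\alpha|\le\rho-1$ and $l=k-|\alpha|$. Let $x\ne0$ be an interior point of $F$ such that $y=x/\gamma(x)$ is interior to a facet. Near $x$, the function $\gamma$ is linear, and $\partial_iy=(e_i-y\,\partial_i\gamma)/\gamma$ is tangent to that facet. By (2.1),
$$
\partial_iH_lJ_\alpha(x)=H_{l-1}J_{\alpha+e_i}(x)+\gamma^{l-1}\,\partial_i\gamma\;J'_\alpha(y).
$$

Next, $T_l\partial^\alpha u'(x)=\int_1^{1/\gamma(x)}t^{-l-1}(\partial^\alpha u')(tx)\,dt$. The function $\partial^\alpha u'$ is Lipschitz on $F$, and it is smooth near $tx$ for all but finitely many $t$. We may therefore differentiate the integral, which gives
$$
\partial_iT_l\partial^\alpha u'(x)=T_{l-1}\partial^{\alpha+e_i}u'(x)-\gamma^{l-1}\,\partial_i\gamma\;\partial^\alpha u'(y).
$$

Since $\partial^\alpha u'(y)=J'_\alpha(y)$, the last terms of the two formulas cancel. Thus $\partial_iu_\alpha=u_{\alpha+e_i}$ outside finitely many hyperplanes. As the $u_\alpha$ are continuous, they satisfy (2.1) on every segment not contained in one of these hyperplanes, and then on all segments by continuity. Hence $u_0\in C^\rho(F)\cap\mathcal P_k(\Sigma_\rho)$, and its trace is $J$. This proves the claim and Theorem 2.2. ∎

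### 4.2. Proof of Theorem 2.4

Let $Q_F$ be the orthogonal projection onto $\mathring P(F)$. We collect the degrees of freedom in the map
$$
\operatorname{dof}J:=\big((J|_v)_v,\ (Q_FJ)_F\big)\in D(X):=\bigoplus_{v\in X}P(v)\ \oplus\bigoplus_{F\subset X,\ \dim F\ge1}\mathring P(F).
$$
For $\dim F\ge1$, we give $D(F)$ the norm $|\cdot|_F$ of an orthogonal sum. On the vertex jets we use the weights $h_F^{2|\alpha|}$, and on the other summands the products (2.2). By induction on the dimension, $\operatorname{dof}$ is injective on $P(F)$.

We construct linear maps $R_F:D(F)\to B(F)$ such that, for all faces $G$ of $F$, all $\xi\in D(F)$ and all $p\in P(F)$,
$$
(R_F\xi)|_G=R_G(\xi|_G),\qquad \operatorname{dof}R_F\xi=\xi,\qquad R_F\operatorname{dof}p=p. \tag{4.1}
$$
At a vertex, $P(v)$ consists of all jets, and $R_v$ is the identity.

Suppose that the maps have been constructed on the proper faces of $F$. By the first identity in (4.1), they glue to a map $R_{\partial F}:D(\partial F)\to B(\partial F)$. Let $E:B(\partial F)\to B(F)$ be the extension of least norm. Let $Y$ be the orthogonal complement of $\operatorname{dof}P(F)$ in $D(F)$. Define $\widetilde R:D(F)\to B(F)$ by
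$$
\widetilde R\operatorname{dof}p:=p\quad(p\in P(F)),\qquad\widetilde R\xi:=E\,R_{\partial F}(\xi|_{\partial F})\quad(\xi\in Y). \tag{4.2}
$$
Then $(\widetilde R\xi)|_{\partial F}=R_{\partial F}(\xi|_{\partial F})$ for all $\xi\in D(F)$. Hence the operator $N:=\mathrm{id}-\operatorname{dof}\widetilde R$ satisfies
$$
(N\xi)|_{\partial F}=0,\qquad N\operatorname{dof}p=0 . \tag{4.3}
$$
Data that vanish on $\partial F$ lie in $\operatorname{dof}\mathring P(F)$, so $N^2=0$. By (4.3), the map $R_F:=\widetilde R(\mathrm{id}+N)$ satisfies (4.1).

Set $A(F):=R_FD(F)=P(F)\oplus\widetilde RY$. By (4.1), the $R_F$ glue to an inverse of $\operatorname{dof}:A(X)\to D(X)$, which proves unisolvence. Finally, $A$ is a system because the restriction $D(F)\to D(\partial F)$ is onto. ∎

### 4.3. Proof of Theorem 2.5

We follow the same scheme, making all the maps commute with $d$.

**Step 1: the complex of degrees of freedom.** Now let $Q_F$ denote the orthogonal projections onto the spaces $Z^j(F)$. Set
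$$
D^j(X):=\bigoplus_{v\in X}P^j(v)\ \oplus\bigoplus_{\dim F\ge1}\big(Z^j(F)\oplus Z^{j+1}(F)\big)\ \oplus\bigoplus_{\dim F=j\ge1}\mathbb R ,
$$
where the sums run over the cells of $X$. Let $\operatorname{dof}J$ have the components $J|_v$, $(Q_FJ,Q_FdJ)$ and $\int_FJ$. The norm $|\cdot|_F$ is defined as before, with the weights $h_F^{2(|\alpha|+j)}$ at the vertices and the Euclidean norm on the real components.

Each $\xi\in D^j(X)$ determines a cellular $j$-cochain $c(\xi)$. It consists of the real components if $j\ge1$, and of the values at the vertices if $j=0$. We denote the coboundary by $d$ as well.

Define $d:D^j(X)\to D^{j+1}(X)$ as follows. It acts as $d$ on the vertex jets and as $(z,z')\mapsto(z',0)$ on the pairs, and $c(d\xi):=d\,c(\xi)$. Then $D^\bullet(X)$ is a complex. By Stokes' formula, $\operatorname{dof}$ commutes with $d$.

**Lemma 4.3.** *If $\xi\in D^{j+1}(X)$ is closed and $c(\xi)=db$, then $\xi=d\xi'$ for some $\xi'\in D^j(X)$. On every element $K\subset X$, this potential satisfies*
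$$
|\xi'|_K\le C(n,r)\,\big(|\xi|_K+|b|_K\big),
$$
*where $|b|_K$ is the Euclidean norm of the values of $b$ on the faces of $K$. Moreover, $c$ induces an isomorphism in cohomology.*

*Proof.* Since $\xi$ is closed, its pairs have the form $(z,0)$. We give $\xi'$ the pairs $(0,z)$ and the cochain $b$. At a vertex $v$, the Taylor polynomial of $\xi|_v$ is a closed form. We take for $\xi'|_v$ the jet of its Poincaré potential centered at $v$, plus the constant $b(v)$ if $j=0$. Then $d\xi'=\xi$, and the bound follows by scaling.

Hence $c$ is injective in cohomology in positive degrees. The same holds in degree zero, because closed data have constant vertex jets and $Z^0(F)=\{0\}$. Finally, every cocycle is the image of closed data: we take all the pairs zero, and the vertex jets constant if $j=0$ and zero otherwise. ∎

**Step 2: the filling spaces.** The map $\operatorname{dof}$ is injective on $P^j(F)$. Indeed, let $\operatorname{dof}p=0$. By induction on the dimension, $p$ has zero trace on $\partial F$. Then $dp\in Z^{j+1}(F)$ by Stokes' formula, so $dp=Q_Fdp=0$. Therefore $p\in Z^j(F)$, and $p=Q_Fp=0$.

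By Lemma 4.3 and the Appendix, the cohomologies of $D^\bullet(F)$ and $P^\bullet(F)$ both consist of the constants in degree zero. So the quotient $D^\bullet(F)/\operatorname{dof}P^\bullet(F)$ is exact.

Let $Y^j$ be the orthogonal complement of $\operatorname{dof}P^j(F)+dD^{j-1}(F)$ in $D^j(F)$. It maps isomorphically onto a complement of the kernel of $d$ in the quotient. Hence $d$ is injective on $Y^j$, and
$$
D^j(F)=\operatorname{dof}P^j(F)\oplus Y^j\oplus dY^{j-1}. \tag{4.4}
$$

**Step 3: the reconstruction.** We construct maps $R_F:D^j(F)\to B^j(F)$ that satisfy (4.1) and commute with $d$. At vertices we take the identity.

Given $R_{\partial F}$, define $\widetilde R$ on the first two summands of (4.4) by (4.2). On the third, set $\widetilde R\,d\xi:=d\widetilde R\xi$ for $\xi\in Y^{j-1}$. Then $\widetilde R$ commutes with $d$. The identity $(\widetilde R\xi)|_{\partial F}=R_{\partial F}(\xi|_{\partial F})$ holds on the first two summands as before, and on the third because $R_{\partial F}$ commutes with $d$. So $N:=\mathrm{id}-\operatorname{dof}\widetilde R$ commutes with $d$ and satisfies (4.3).

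We claim that $N^2\xi=0$ for closed $\xi\in D^j(F)$. If $j=0$, then $\xi$ represents a constant, and $N\xi=0$. If $j\ge1$, write $\xi=d\xi'$. Since $N\xi'$ vanishes on $\partial F$, its cochain is either zero or of top degree on $F$, and so has zero coboundary. The only nonzero component of $N\xi=dN\xi'$ is therefore a pair $(z,0)$ on $F$, with $z\in Z^j(F)$. This means that $N\xi=\operatorname{dof}z$, and the claim follows from (4.3).

For arbitrary $\xi$, we get $dN^2\xi=N^2d\xi=0$. Applying the claim once more gives $N^4=0$. Therefore
$$
R_F:=\widetilde R\,(\mathrm{id}+N+N^2+N^3)
$$
commutes with $d$ and satisfies (4.1).

**Step 4: conclusion.** Set $A^j(F):=R_FD^j(F)$ and $\delta A^j(F):=\widetilde RY^j$. Since $\operatorname{dof}\widetilde R=\mathrm{id}-N$ is invertible, $\widetilde R$ is injective with range $A^j(F)$. So (4.4) gives the stated decomposition.

As in Section 4.2, each $A^j$ is a system and $\operatorname{dof}:A^j(X)\to D^j(X)$ is bijective, which is (a). Its inverse $R$ commutes with $d$, and $\Pi^j=R\operatorname{dof}$, which gives (b). Lemma 4.3 gives (c). ∎

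## 5. Proofs of the results in Section 3

### 5.1. Proof of Theorem 3.1

Condition (ii) of Definition 2.1 holds by construction. For (i), let $\sigma\in\Sigma(F)$ meet a facet $G$ in dimension $m-1$. Then $m$ vertices of $\sigma$ lie in $G$. None of them is one of the $a_i$, so they are the vertices of some $\tau\in\Sigma(\partial F)$. Since $\tau\subset G$, we have $\sigma\cap G=\tau\in\Sigma(G)$.

By induction, for each $\sigma\in\Sigma(K)$ there is a chain of faces $F_0\subset\dots\subset F_n=K$, with $\dim F_i=i$, such that every vertex of $\sigma$ is $F_0$ or one of the points chosen in $F_1,\dots,F_n$. Each chain provides $n(r+1)+1$ points, and a simplex has $(n+1)!$ chains. ∎

### 5.2. Proof of Theorem 3.2

We argue by induction on $m$, starting from a point. The copies of $\Delta^{m-1}$ on the facets of the reference $m$-simplex $F$ form a triangulation $L$ of $\partial F$ that is invariant under permutations. Choose generic points $a_0,\dots,a_r$. We must triangulate $F$, without subdividing $L$, so that each $\sigma\in L*\{a_0,\dots,a_r\}$ is a union of simplices.

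Call a subdivision of $F$ into a complex of convex polytopes *good* if it contains $L$ as a subcomplex. Two operations preserve this property:

1. taking the common refinement of two good subdivisions;
2. cutting all polytopes along $\{g=0\}$, where $g$ is continuous, affine on each polytope, and nonnegative on $\partial F$.

Fix $\sigma$. The set $\tau:=\sigma\cap\partial F$ is a simplex of $L$ or is empty. Start from the cone over $L$ with apex $a_0$, which is good. On it, define two continuous piecewise affine functions. The function $\mu$ equals $1$ at $a_0$ and $0$ on $\partial F$. The function $w$ equals $1$ at the vertices of $L$ outside $\tau$ and $0$ at all other vertices.

On $\sigma$, the function $\mu$ vanishes only on $\tau$, where $w=0$. Checking the vertices of the intersections of $\sigma$ with the simplices of the cone, we find $M$ such that
$$
g:=w-M\mu\le0\quad\text{on }\sigma .
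$$
Since $g=w\ge0$ on $\partial F$, we may cut along $\{g=0\}$. After this cut, $g^+:=\max\{g,0\}$ is affine on each polytope.

Let $\lambda_0,\dots,\lambda_m$ be the barycentric coordinates of $\sigma$, and put $g_i:=\lambda_i+M'g^+$. At the vertices of $\tau$ we have $\lambda_i\ge0$, and at the other vertices of $L$ we have $g^+=1$. So $g_i\ge0$ on $\partial F$ for large $M'$, and we may cut along each $\{g_i=0\}$. In the resulting good subdivision,
$$
\sigma=\{g\le0\}\cap\bigcap_i\{g_i\ge0\}
$$
is a union of polytopes.

Now take the common refinement of these subdivisions, for all $\sigma$, and of their images under all permutations. By increasing dimension, replace each polytope not in $L$ by the cone from its centroid over its triangulated boundary. The result is an invariant triangulation $\Delta^m$ that contains $L$. This proves (a). Part (b) follows, since Definition 2.1 is affine invariant.

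For (c), the spline space is $S^\rho_k(\overline\Omega)$, by Theorem 2.2(a). Let $\mathring S(F)$ be the subspace of $S^\rho_k(F)$ with zero trace on $\partial F$, and the whole space if $F$ is a vertex. Add the cells one at a time, by increasing dimension. By Theorem 2.2(b), each restriction $S^\rho_k(X\cup F)\to S^\rho_k(X)$ is onto, with kernel $\mathring S(F)$. So the dimension is $\sum_F\dim\mathring S(F)$. By affine equivalence, the summand is the same for all cells of a given dimension.

Finally, extend each member of a basis of $\mathring S(F)$ by zero to the cells that do not contain $F$, and then to the others by Theorem 2.2(b). The resulting functions have the required supports. They are triangular with respect to the ordering of the cells, so they form a basis. ∎

### 5.3. Proofs of Theorems 3.3 and 3.4

Apply Theorems 2.4 and 2.5 to the systems of Theorem 2.2, with $k=r+1$. We only need to show that $\mathring P(F)$ and $Z^j(F)$ are trivial.

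Let $J$ be the jet of order $\rho\ge0$ on $F$ of a polynomial of degree $\rho+1$, and suppose that it vanishes at the vertices. For $|\alpha|=\rho$, the function $J_\alpha$ is affine, so it vanishes on $F$. By (2.1), with $x$ a vertex, and downward induction on $|\alpha|$, we get $J=0$.

The only case not covered is $j=n=r+1$. There, $Z^n(K)$ consists of the constant forms with zero integral, and is trivial as well. ∎

### 5.4. Proof of Theorem 3.5

**Step 1: scaling.** Pull the construction on $K$ back by an affine map $\Phi$ from the reference simplex, and orient the faces accordingly. The spaces $B^j(F)$, $P^j(F)$, $\mathring P^j(F)$, $Z^j(F)$ and $D^j(F)$ then become independent of $K$. So do $d$, the traces and the integrals.

Only the inner products depend on $K$. By the weights in (2.2), they are continuous functions of the matrix $D\Phi/h_K$, which stays in a compact subset of $GL(n)$ determined by $\theta$. The maps $Q_F$, $\operatorname{dof}$ and $E$ depend continuously on the inner products. So do the spaces $Y$ and $Y^j$, as they are orthogonal complements of the ranges of continuous families of linear maps of constant rank; see (4.4). By induction on the faces, $R_K$ also depends continuously on $D\Phi/h_K$.

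Compactness and the equivalence of norms on the reference simplex now give, for $\eta\in A^j(K)$ and $0\le l\le r+1-j$,
$$
h_K^{l}\,|\eta|_{W^{l,p}(K)}\le C\,h_K^{n/p-j}\,|\operatorname{dof}\eta|_K\le C'\,\|\eta\|_{L^p(K)}. \tag{5.1}
$$

**Step 2: approximation.** Let $q_K$ be the $L^2(K)$-projection of $\omega$ onto $\mathcal P_{k-j}\otimes\Lambda^j$, regarded as a polynomial form on $\mathbb R^n$. For each cell $F$, choose an element $K_F\supset F$. Let $I_h\omega$ have on $F$ the degrees of freedom of $q_{K_F}$.

Then $I_h\omega-q_K$ belongs to $A^j(K)$, and its degrees of freedom on a face $F$ are those of $q_{K_F}-q_K$. By (5.1),
$$
h_K^l\,|I_h\omega-q_K|_{W^{l,p}(K)}\le C\max_{F\subset K}\|q_{K_F}-q_K\|_{L^p(K)} .
$$
Since $\Omega$ is Lipschitz, the elements around a vertex are connected through facets, are bounded in number, and have comparable diameters. The Bramble–Hilbert lemma on $\Omega_K$, used as in [23], bounds the right-hand side by $Ch_K^s|\omega|_{W^{s,p}(\Omega_K)}$. The same bound holds for $h_K^l|\omega-q_K|_{W^{l,p}(K)}$. This proves (a).

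**Step 3: stability.** Let $h$ be the mesh size, and let $\|\cdot\|$ be the $L^2(\Omega)$-norm. We use two known results.

- If $w\in L^2$ is the exterior derivative of an $L^2$ form on a bounded Lipschitz domain, then $w=d\zeta$ with $\|\zeta\|_{H^1}\le C\|w\|$; see [10].
- On quasi-uniform meshes, there are projections $\pi$ onto the Whitney forms that commute with $d$ and satisfy $\|\zeta-\pi\zeta\|\le Ch\|\zeta\|_{H^1}$; see [3, Section 5].

Write $c(\cdot)$ also for the cochain of integrals of a form. Let $w$ be the Whitney form with $c(w)=c(\omega)$. It is exact, and $\|w\|\le C\|\omega\|$ by (5.1). Choose $\zeta$ as above, so that $d\pi\zeta=w$.

The data $\xi:=\operatorname{dof}(\omega-dI_h\zeta)$ are closed, and $c(\xi)=db$ for $b:=c(\pi\zeta-I_h\zeta)$. Take $\xi'$ from Lemma 4.3 and set $\eta:=I_h\zeta+R\xi'$. Then
$$
d\eta=dI_h\zeta+R\xi=\omega .
$$
Since $k-j\ge1$, the form $\pi\zeta-I_h\zeta$ belongs to $A^j(K)$ on each element. So Lemma 4.3, (5.1) and part (a) give
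$$
\|R\xi'\|_{H^1}\le C\big(\|\omega-dI_h\zeta\|+h^{-1}\|\pi\zeta-I_h\zeta\|\big)\le C\big(\|\omega\|+\|\zeta\|_{H^1}\big).
$$
As $\|I_h\zeta\|_{H^1}\le C\|\zeta\|_{H^1}\le C\|\omega\|$, part (b) follows. ∎

## 6. Conclusion

We have shown that the lowest degree of a $C^r$ macro-element on arbitrary meshes is $r+1$ in every dimension. It is attained with vertex degrees of freedom only and, on shape-regular simplicial meshes, with optimal approximation. For $r\ge n-1$, an element of this kind is the first space of a commuting exact sequence of maximal smoothness.

The low degree is paid for by the number of polynomial pieces. Our splits are much larger than the classical ones, and we have not tried to make them small, although the number of global unknowns does not depend on their size. The smallest split that supports, for instance, $C^2$ cubics on a tetrahedron remains unknown. We also leave open whether these spaces can be chosen to have nonnegative bases.

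## Appendix: exactness of the polynomial sequences

We show that, for $n-1\le r\le k-1$, the sequence
$$
0\to\mathbb R\to P^0(F)\to\dots\to P^n(F)\to0
$$
is exact on every cell $F$. If $\dim F=n$, this is the polynomial de Rham sequence, which is exact [3].

Let $m=\dim F<n$. Choose coordinates $(x,z)\in\mathbb R^m\times\mathbb R^{n-m}$ with $F\subset\{z=0\}$. Then $P^j(F)$ is the quotient of $\mathcal P_{k-j}\otimes\Lambda^j$ by the span $M^j$ of the monomial forms
$$
x^\alpha z^\beta\,dx_I\wedge dz_L\qquad\text{with }|\beta|>r-j .
$$
Let $\kappa$ be the contraction with $\sum_iz_i\,\partial/\partial z_i$. We have $dM^j\subset M^{j+1}$ and $\kappa M^j\subset M^{j-1}$, so both operators act on the quotients.

They preserve the weight $|\beta|+|L|$. By Cartan's formula, $d\kappa+\kappa d$ is multiplication by this weight. Hence the part of positive weight is exact.

The forms of weight zero have $j\le m\le r$, so none of these monomials lies in $M^j$. They form the polynomial de Rham sequence on $\mathbb R^m$, whose only cohomology consists of the constants. ∎
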